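\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\bL{\mathbb{L}}
\def\bT{\mathbb{T}}
\def\bV{\mathbb{V}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\fg{{\mathfrak g}}
\def\hg{\hat{\mathfrak g}}
\def\sa{{\mathsf a}}
\def\lu{{\mathsf l}}
\def\ru{{\mathsf r}}
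\def\vac{\mathbf{1}}
\def\ra{\rightarrow}
\def\bx{\boxtimes}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\pagestyle{plain}

\title{Howe duality for affine commutants at negative level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a simple vertex algebra of CFT type containing an affine vertex algebra $\Theta$ whose level lies below the critical level, in the range of the Kazhdan--Lusztig equivalence. In general $\Theta$ does not act semisimply and its commutant $\cC$ is not simple. We prove that Howe duality holds nevertheless, with no hypothesis on $\cC$. The modes of each of $\Theta$ and $\cC$ are dense in the centralizer of the other, and the indecomposable $\Theta$-summands of $\cV$ are in bijection with its simple $\cC$-subquotients. This applies to invariant chiral differential operators for arbitrary connected reductive groups. For the classical dual pairs it gives a bosonic level-rank duality, which pairs tilting modules with simple modules.
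\end{abstract}

\maketitle

\section{Introduction}

Let $\cV$ be a vertex algebra, and let $\Theta\subset\cV$ be an affine vertex algebra attached to a reductive Lie algebra $\fg$. The {\it commutant} $\cC=\Com(\Theta,\cV)=\cV^{\fg[t]}$ of \cite{FZ} acts on $\cV$ by operators that commute with $\hg$. One would like to know whether it accounts for all such operators, and how the modules over the two algebras are paired inside $\cV$. The model is Howe duality \cite{H}. If a reductive group $G$ acts on a vector space $V$, then $\cO(V)=\bigoplus E_\lambda\otimes N_\lambda$, where the $E_\lambda$ are the irreducible $G$-modules that occur and the $N_\lambda$ are pairwise nonisomorphic simple modules over the ring $\cD(V)^G$ of invariant differential operators. Statements of this form are known for orbifolds of vertex algebras \cite{DLM,KR}, for Heisenberg cosets \cite{CKLR}, and for the level-rank dualities inside free fermions \cite{F,Ha}. For more general cosets they are part of the mirror equivalence theorems of \cite{Lin,CKM,MI}, where $\Theta$ is assumed to act semisimply and the relevant $\cC$-modules are assumed to lie in a vertex tensor category.

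The chiral version of Howe's own setting is not covered by these results. Here $\cV$ is the $\beta\gamma$-system $\cS(V)$, and $\cC=\cS(V)^{\fg[t]}$ is the algebra of invariant chiral differential operators. The level is a negative integer, so $\Theta$ seldom acts semisimply, and very little is known about $\cC$-modules. Lian and Linshaw \cite{LL} and Linshaw, Schwarz and Song \cite{LSS} used invariant theory on arc spaces to find generators of $\cC$ for certain representations of the classical groups, and deduced in some of these cases that $\Theta$ and $\cC$ are mutual commutants as vertex algebras. Further cases were treated in \cite{LS}. The deformation method of \cite{CL} describes affine cosets only at generic level. Recently Arakawa, Dai and Song \cite{ADS} determined the finitely strongly generated modules over a related algebra, the BRST reduction at twice the critical level, when $G$ acts freely outside codimension two.

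In this paper we prove Howe duality for affine commutants below the critical level. We assume that $\cV$ is simple of CFT type, and that the level is {\it good} in the sense of Definition \ref{def:good}. By the work of Kazhdan and Lusztig, every integer level below the critical one is good in type $A$, and all but finitely many are good in each of the other types. Nothing is assumed about $\cC$. Let $U(\Theta)$ and $U(\cC)$ be the algebras of operators on $\cV$ generated by the modes of $\Theta$ and $\cC$. Our main result, Theorem \ref{thm:main}, is that
\begin{equation}\label{eq:intro1}
\End_{\Theta}(\cV)=\overline{U(\cC)},\qquad \End_{\cC}(\cV)=\overline{U(\Theta)},
\end{equation}
where the bar denotes closure under pointwise convergence. It follows that in the decomposition
\begin{equation}\label{eq:intro2}
\cV\cong\bigoplus_X X\otimes N_X
\end{equation}
of $\cV$ into indecomposable $\hg$-modules, the multiplicity spaces $N_X$ are pairwise nonisomorphic simple $\cC$-modules. Each simple $\hg$-subquotient of $\cV$ is paired with exactly one simple $\cC$-module, as in the theta correspondence. The tensor category generated by $\cV$, which is a category of modules over a quantum group, embeds fully faithfully and contravariantly into the category of $\cC$-modules. We also show that $\cC$ is simple exactly when $\Theta$ acts semisimply, and that $N_X$ is a module over the simple quotient of $\cC$ exactly when $X$ has nonzero quantum dimension.

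The proof uses tensor products only on the affine side. A four-point function of $\cV$ is rational, and it can be expanded in conformal blocks of $\Theta$ in two channels. We show that the coefficients of the two expansions span the same finite-dimensional space of blocks. Below the critical level the most singular term of either expansion comes from $\Theta$ itself, and rigidity then converts this equality of spans into a formula for an arbitrary $\hg$-homomorphism in terms of modes of $\cC$. Isolating the vacuum channel of a four-point function is a familiar idea from proofs of rigidity and from the semisimple theory cited above. What is new here is that it can be done without semisimplicity and without any tensor structure for $\cC$.

For $\cS(V)$ the theorem applies to any connected reductive group, whether or not generators of $\cC$ are known. If $V$ has a closed orbit with trivial stabilizer, we show that the modules $X$ in \eqref{eq:intro2} are precisely the indecomposable tilting modules. This step adapts the localization argument of \cite{ADS}. For instance, when $m\geq 2n+1$ we obtain
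$$\cS(\C^n\otimes\C^m)\cong\bigoplus_\lambda \bT_\lambda\otimes \bL_{-n}(\tilde\lambda),$$
where $\bT_\lambda$ runs over the tilting $\widehat{\mathfrak{gl}}_n$-modules of level $-m$, and the $\bL_{-n}(\tilde\lambda)$ are simple $\widehat{\mathfrak{sl}}_m$-modules of level $-n$. This resembles Howe duality in positive characteristic \cite{Do,AR}. Tilting modules also occur in the study of chiral differential operators on $G$ in \cite{Zhu}. As another application, we show that for $n<m\leq 2n$ the commutant of $\widehat{\mathfrak{gl}}_n$ is strictly larger than the affine algebra of $\mathfrak{sl}_m$, which answers a question left open in \cite{LS}.

Some restriction on the level is necessary. For $n\geq 2$ the action of $\widehat{\mathfrak{gl}}_n$ on $\cS(\C^n)$ lies above the critical level, and its commutant is $\C$ by \cite{LSS}, so \eqref{eq:intro1} fails. We expect that every level below the critical one is good, but we do not prove this. Our method also leaves aside the question of whether $\cC$ is strongly finitely generated.

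\section{Vertex algebras}

We work over $\C$, and vertex algebras are allowed to have an odd part. The field of an element $a$ is $Y(a,z)=a(z)=\sum_n a_{(n)}z^{-n-1}$. Homomorphisms of modules are not required to respect parity. We say that $\cV$ is of {\it CFT type} if it has a conformal vector $L$ whose weight grading $\cV=\bigoplus_{n\in\frac12\Z_{\geq0}}\cV_n$ satisfies
$$\dim\cV_n<\infty,\qquad \cV_0=\C\vac,\qquad L_1\cV_1=0.$$
If $\cV$ is also simple, it carries a nondegenerate invariant bilinear form \cite{FHL,Li}. For this form, the modes $L_n$ and $L_{-n}$ of any quasi-primary Virasoro element are adjoint, and
\begin{equation}\label{eq:form}
\big(\vac,\,Y(e^{L_1}e^{\pi iL_0}a,1)b\big)=(a,e^{L_1}b),\qquad a,b\in\cV.
\end{equation}

\begin{example}[Affine vertex algebras]
Let $G$ be a connected reductive group with Lie algebra $\fg$, and let $\kappa$ be an invariant symmetric bilinear form on $\fg$. We write $\hg$ for the corresponding affine Lie algebra. For a dominant weight $\lambda$ of $G$, let $E_\lambda$ be the irreducible $G$-module, $\bV_\lambda$ the Weyl module induced from it, and $\bL_\lambda$ the simple quotient of $\bV_\lambda$. Then $\bV_0=V^\kappa(\fg)$ is the universal affine vertex algebra.

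On a simple ideal $\fg_j$, the form $\kappa$ is $k_j$ times the normalized Killing form. We call $\kappa$ {\it negative} if each $k_j+h_j^\vee$ is a negative real number and $\kappa$ is real and negative definite on the cocharacters of the center of $G$. In this case $V^\kappa(\fg)$ has the Sugawara conformal vector $L^\fg$, and $L^\fg_0$ acts on the top $E_\lambda$ of $\bV_\lambda$ by a real number
\begin{equation}\label{eq:neg}
h_\lambda\leq0 .
\end{equation}
A proper submodule of $\bV_0$ would have its top in positive weight, so $V^\kappa(\fg)$ is simple.
\end{example}

\begin{example}[$\beta\gamma$-systems]
Let $V$ be a finite-dimensional vector space. The vertex algebra $\cS(V)$ is generated by even fields $\beta^x$ and $\gamma^{x'}$, linear in $x\in V$ and $x'\in V^*$. The $\beta$'s commute among themselves, as do the $\gamma$'s, and
$$\beta^x(z)\gamma^{x'}(w)\sim\langle x',x\rangle(z-w)^{-1}.$$
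We use the conformal vector for which all the generators are primary of weight $\frac12$. Then $\cS(V)$ is simple of CFT type. It is also graded by {\it charge}, the number of $\gamma$'s minus the number of $\beta$'s. The polynomials in the $\gamma$'s form a copy of $\cO(V)$, and those in the $\beta$'s form a copy of $\cO(V^*)$. An action of $G$ on $V$ gives a homomorphism $V^\kappa(\fg)\ra\cS(V)$ with $\kappa(\xi,\eta)=-\Tr_V(\xi\eta)$, whose currents are primary of weight one.
\end{example}

For a subalgebra $\cA\subset\cV$, the commutant $\Com(\cA,\cV)$ consists of the elements killed by $a_{(n)}$ for all $a\in\cA$ and $n\geq0$. Two subalgebras form a {\it Howe pair} if each is the commutant of the other. Let $U(\cA)\subset\End(\cV)$ be the associative algebra generated by the modes of $\cA$. We write $\overline{U(\cA)}$ for the set of operators $T$ on $\cV$ such that, on every finite-dimensional subspace, $T$ agrees with some element of $U(\cA)$.

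\section{Graded and tensor structures}

\subsection{The Kazhdan--Lusztig category}\label{sec:KL}
Let $\kappa$ be negative and put $\Theta=V^\kappa(\fg)$. Let $\cK$ be the category of $\Theta$-modules of finite length whose composition factors are among the $\bL_\lambda$, and on which the center of $\fg$ acts semisimply. Its objects have finite-dimensional generalized weight spaces, so its morphism spaces are finite-dimensional. An unadorned $\Hom$ will mean homomorphisms of $\hg$-modules.

For simple $\fg$, Kazhdan and Lusztig \cite{KL} made $\cK$ into a braided tensor category. By \cite{Z,Hu} this is a vertex tensor category in the sense of \cite{HLZ}. The same holds for abelian $\fg$ by \cite{CKLR}, and hence for reductive $\fg$ by the results on Deligne products in \cite{CKM,MII}. We write $\bx$ for the tensor product,
$$\sa:X_1\bx(X_2\bx X_3)\ra(X_1\bx X_2)\bx X_3$$
for the associativity isomorphism, and $\lu,\ru$ for the unit isomorphisms. We need two properties from \cite{HLZ}.

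First, there is a natural logarithmic intertwining operator $\cY(\cdot,x)$ of type $\binom{X_1\bx X_2}{X_1\ X_2}$, and every logarithmic intertwining operator of type $\binom{Z}{X_1\ X_2}$ is $f\circ\cY$ for a unique $f\in\Hom(X_1\bx X_2,Z)$. Setting $x=1$ and $\log x=0$ identifies intertwining operators with $P(1)$-intertwining maps. For $b\in\Theta$ we have
\begin{equation}\label{eq:units}
\lu\,\cY(b,x)a=Y(b,x)a,\qquad \ru\,\cY(a,x)b=e^{xL^\fg_{-1}}Y(b,-x)a.
\end{equation}

The second property describes $\sa$. Let $\cR_x$ be the ring of formal series $\sum_{s\in\mathbb R}p_s(\log x)x^s$, where the $p_s$ are polynomials and only finitely many of them are nonzero below any given bound on $s$. Looking at leading terms shows that $\cR_x$ is an integral domain. We use the variables
$$w,\qquad u=1-w,\qquad y=u/w,$$
and we regard real powers and logarithms of $w=(1+y)^{-1}$ and $u=y(1+y)^{-1}$ as elements of $\cR_y$. Let $Z'$ denote the graded dual of $Z$. For $\theta\in\Hom(X_1\bx(X_2\bx X_3),Z)$ and $\tau=a'\otimes a_1\otimes a_2\otimes a_3\in Z'\otimes X_1\otimes X_2\otimes X_3$, put
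\begin{equation}\label{eq:blocks}
\begin{split}
\theta^{\rm p}(\tau)&=\langle a',\theta\,\cY(a_1,1)\cY(a_2,w)a_3\rangle\in\cR_w,\\
\theta^{\rm i}(\tau)&=\langle a',\theta\,\sa^{-1}\cY(\cY(a_1,u)a_2,w)a_3\rangle\in\cR_y.
\end{split}
\end{equation}
These series involve bounded powers of the logarithms. They converge absolutely for $0<w<1$ and $0<y<1$, respectively, and they have the same sum $\theta(\tau;w)$ for $\frac12<w<1$. For any one such $w$, the functional $\tau\mapsto\theta(\tau;w)$ determines $\theta$.

\begin{defn}\label{def:good}
A negative level $\kappa$ is {\it good} if $\cK$ is rigid and has enough projectives.
\end{defn}

A level is good if its restriction to each simple ideal is good. For simple $\fg$, it is good whenever the Kazhdan--Lusztig functor identifies $\cK$ with the tensor category of finite-dimensional modules over the corresponding quantum group, since that category is rigid and has enough projectives \cite{APW,An}. By \cite{KL,Lu}, this happens in the following cases; see also \cite{T}.
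\begin{enumerate}
\item $k+h^\vee$ is irrational.
\item $\fg$ has type $A$ and $k+h^\vee$ is any negative integer.
\item $k+h^\vee$ is a negative integer below a bound depending only on $\fg$.
\end{enumerate}
At a good level $\cK$ is a ribbon category, $\bx$ is exact, and projective objects are injective \cite[\S\S4.2, 6.1]{EGNO}. We write $X^*$ for the dual of $X$, and $\qdim X$ for its quantum dimension.

\subsection{The grading by the commutant}
From now on $\kappa$ is a good level and $\cV$ is a simple vertex algebra of CFT type containing $\Theta=V^\kappa(\fg)$. We assume that the currents are even and primary of weight one, and that their zero modes integrate to an action of $G$. The commutant $\cC=\Com(\Theta,\cV)$ contains the quasi-primary Virasoro element $L'=L-L^\fg$. Put $D=L'_0$. Let $\cV^h$ be the generalized eigenspace of $D$ with eigenvalue $h$, and let $\pi_h$ be the projection onto it. Each $\cV^h$ is a $\hg$-submodule, and $L'_n$ restricts to a homomorphism $\cV^h\ra\cV^{h-n}$. Since $D$ is self-adjoint, the $\cV^h$ are mutually orthogonal and the form is nondegenerate on each of them.

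\begin{lemma}\label{lem:grading}
The eigenvalues $h$ are real and nonnegative, and only finitely many lie below any given bound. Each $\cV^h$ belongs to $\cK$, and $\cV^0=\Theta$. In particular, $\Theta$ and $\cC$ form a Howe pair.
\end{lemma}

\begin{proof}
Let $Q$ be a nonzero subquotient of $\cV^h$. It is graded by $L_0=L_0^\fg+D$. Its lowest weight space, say of weight $n\geq0$, is killed by $t\fg[t]$ and contains some $E_\lambda$. Hence $n-h=h_\lambda$, and \eqref{eq:neg} gives $h\geq n\geq0$. So every nonzero subquotient of $\cV^h$ has a nonzero component of weight at most $h$, and therefore
$$\sum_{h\leq H}\operatorname{length}\cV^h\leq\sum_{n\leq H}\dim\cV_n.$$
This proves the assertions about the eigenvalues and shows that $\cV^h\in\cK$. For $H=0$ it gives $\cV^0=\Theta$. Finally, an element that commutes with $\cC$ is killed by $D$, so it lies in $\Theta$.
\end{proof}

\subsection{Multiplication and pairing}
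Fix $h,h_1,h_2$. The map $a\otimes b\mapsto\pi_hY(a,1)b$ on $\cV^{h_1}\otimes\cV^{h_2}$ is a $P(1)$-intertwining map for $\Theta$, so it defines a morphism
$$\mu_h:\cV^{h_1}\bx\cV^{h_2}\ra\cV^h.$$
The source of $\mu_h$ will always be clear from the context. The $x$-dependence of $Y(a,x)$ is governed by $L_0$, and that of $\cY(a,x)$ by $L_0^\fg=L_0-D$. Hence
\begin{equation}\label{eq:mu}
\pi_hY(a,x)b=x^D\mu_h(x^{-D}\bx x^{-D})\,\cY(a,x)b.
\end{equation}
On $\cV^h$, the operator $x^D$ is $x^h$ times a polynomial in $\log x$ whose coefficients are polynomials in $D$, and whose constant term is $1$. By \eqref{eq:units} and skew-symmetry,
\begin{equation}\label{eq:muunit}
\mu_h=\lu\ \text{ on }\ \Theta\bx\cV^h,\qquad \mu_h=\ru\ \text{ on }\ \cV^h\bx\Theta.
\end{equation}

We identify $c\in\cC$ with the homomorphism $\Theta\ra\cV$ sending $\vac$ to $c$, so that $\cC=\Hom(\Theta,\cV)$. Its weight $h''$ component is $\Hom(\Theta,\cV^{h''})$. For $c$ in this component and $a\in\cV^h$,
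\begin{equation}\label{eq:mode}
\mu_{h'}(c\bx1)\lu^{-1}(a)=\pi_{h'}Y(c,1)a=c_{(h''+h-h'-1)}a.
\end{equation}
The right side is understood to be zero if the index is not an integer.

\begin{lemma}\label{lem:pairing}
Let $X=\cV^h$, and define
$$e=\sum_{j\geq0}\frac1{j!}\,\mu_0\big((L'_1)^j\bx1\big):X\bx X\ra\Theta.$$
Then $e$ is the evaluation map of a duality between $X$ and itself. In particular, there is a morphism $\iota:\Theta\ra X\bx X$ such that
\begin{equation}\label{eq:zigzag}
\ru\,(1\bx e)\,\sa^{-1}(\iota\bx1)\,\lu^{-1}=1_X.
\end{equation}
\end{lemma}

\begin{proof}
By rigidity, $e$ corresponds to a morphism $X\ra X^*$, and we must show that this is an isomorphism. Both objects have the same length, so it suffices to prove injectivity. If $b$ is in the kernel, then $e\,\cY(a,1)b=\pi_0Y(e^{L_1'}a,1)b$ vanishes for all $a\in X$. Replace $a$ by $e^{L_1^\fg}e^{\pi iL_0}a$, which again lies in $X$, and pair with $\vac$. By \eqref{eq:form} and the orthogonality of the $\cV^h$, we get
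$$0=(a,e^{L_1}b)=(a,e^{L_1^\fg}b)\qquad\text{for all }a\in X.$$
Thus $b=0$.
\end{proof}

\section{The duality theorem}

We begin with the form of associativity that drives the argument.

\begin{lemma}\label{lem:crossing}
Let $X_j=\cV^{h_j}$ for $j=1,2,3$, and let $\cH=\Hom(X_1\bx(X_2\bx X_3),\cV^h)$.
\begin{enumerate}
\item The element $\mu_h(1\bx\mu_0)\in\cH$ is a linear combination of morphisms $D^j\mu_h(\nu\bx D^k)\,\sa$, where $j,k\geq0$ and $\nu\in\Hom(X_1\bx X_2,\cV^{h'})$ for some $h'$.
\item The element $\mu_h(\mu_0\bx1)\,\sa\in\cH$ is a linear combination of morphisms $\mu_h(1\bx\nu)$, where $\nu\in\Hom(X_2\bx X_3,\cV^{h'})$ for some $h'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\begin{align*}
\Phi^{\rm p}&=\sum_{h'}\mu_h\big(1\bx w^D\mu_{h'}(w^{-D}\bx w^{-D})\big)\in\cH\otimes\cR_w,\\
\Phi^{\rm i}&=\sum_{h'}w^D\mu_h\big(y^D\mu_{h'}(u^{-D}\bx u^{-D})\bx w^{-D}\big)\,\sa\in\cH\otimes\cR_y.
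\end{align*}
These sums make sense by Lemma \ref{lem:grading}, because the term indexed by $h'$ has order at least $h'-h_2-h_3$ in $w$, respectively $h'-h_1-h_2$ in $y$. Only $h'=0$ contributes to the lowest order. So the coefficient of $w^{-h_2-h_3}(\log w)^0$ in $\Phi^{\rm p}$ is $\mu_h(1\bx\mu_0)$, and the coefficient of $y^{-h_1-h_2}(\log y)^0$ in $\Phi^{\rm i}$ is $\mu_h(\mu_0\bx1)\sa$. Every coefficient of $\Phi^{\rm i}$ is a linear combination of the morphisms listed in (1), and every coefficient of $\Phi^{\rm p}$ is a linear combination of those listed in (2). It is therefore enough to show that the coefficients of $\Phi^{\rm p}$ and of $\Phi^{\rm i}$ span the same subspace of $\cH$. Since $\cH$ is finite-dimensional, this amounts to
\begin{equation}\label{eq:sigma}
\sigma(\Phi^{\rm p})=0\iff\sigma(\Phi^{\rm i})=0\qquad\text{for every }\sigma\in\cH^*.
\end{equation}

Choose a basis $\theta_1,\dots,\theta_r$ of $\cH$, and write $\Phi^{\rm p}=\sum f_j^{\rm p}\theta_j$ and $\Phi^{\rm i}=\sum f_j^{\rm i}\theta_j$. For $\tau$ as in \eqref{eq:blocks}, put
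\begin{align*}
F^{\rm p}(\tau)&=\langle a',\pi_hY(a_1,1)Y(a_2,w)a_3\rangle,\\
F^{\rm i}(\tau)&=\langle a',\pi_hY(Y(a_1,u)a_2,w)a_3\rangle.
\end{align*}
By associativity in $\cV$, these are the expansions at $w=0$ and $y=0$ of a single rational function, which has no poles away from $w=0,1,\infty$. Applying \eqref{eq:mu} twice and using the naturality of $\cY$, we obtain the formal identities
\begin{equation}\label{eq:expand}
F^{\rm p}(\tau)=\sum_jf_j^{\rm p}\,\theta_j^{\rm p}(\tau)\ \text{ in }\cR_w,\qquad
F^{\rm i}(\tau)=\sum_jf_j^{\rm i}\,\theta_j^{\rm i}(\tau)\ \text{ in }\cR_y.
\end{equation}

We do not know beforehand that the series $f_j^{\rm p}$ and $f_j^{\rm i}$ converge, so we eliminate them. At a fixed point $w_0\in(\frac12,1)$, the functionals $\theta_j(\,\cdot\,;w_0)$ are linearly independent. Hence there are $\tau_1,\dots,\tau_r$ such that $\det\big(\theta_j(\tau_l;w_0)\big)\neq0$. For $\bullet\in\{{\rm p},{\rm i}\}$, set
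$$\Delta^\bullet=\det\big(\theta_j^\bullet(\tau_l)\big),\qquad
B^\bullet=\det\begin{pmatrix}
\theta_1^\bullet(\tau_1)&\cdots&\theta_r^\bullet(\tau_1)&F^\bullet(\tau_1)\\
\vdots&&\vdots&\vdots\\
\theta_1^\bullet(\tau_r)&\cdots&\theta_r^\bullet(\tau_r)&F^\bullet(\tau_r)\\
\sigma(\theta_1)&\cdots&\sigma(\theta_r)&0
\end{pmatrix}.$$
Both $\Delta^{\rm p}$ and $\Delta^{\rm i}$ are nonzero, since they converge to a nonzero value at $w_0$. Column operations and \eqref{eq:expand} give
$$B^\bullet=-\Delta^\bullet\,\sigma(\Phi^\bullet).$$
As $\cR_w$ and $\cR_y$ are domains, $\sigma(\Phi^\bullet)=0$ if and only if $B^\bullet=0$.

The series $B^{\rm p}$ and $B^{\rm i}$ converge absolutely for $0<w<1$ and $0<y<1$, and their sums are analytic and agree for $\frac12<w<1$. If one of the series is zero, the sum of the other vanishes on its whole interval of convergence. That series is then zero as well, because a nonzero series with bounded powers of the logarithm is asymptotic to its leading term. This proves \eqref{eq:sigma}.
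\end{proof}

\begin{lemma}\label{lem:density}
Every $f\in\Hom(\cV^h,\cV^{h'})$ is the restriction to $\cV^h$ of a linear combination of operators $D^jc_{(n)}D^k$ with $c\in\cC$. The elements $c:\Theta\ra\cV$ can be chosen to factor through $f(\cV^h)\bx\cV^h$.
\end{lemma}

\begin{proof}
Let $X=\cV^h$. For each $l\geq0$, apply Lemma \ref{lem:crossing}(1) with $X_1=\cV^{h'}$, $X_2=\cV^{h-l}$, $X_3=X$ and target $\cV^{h'}$. By \eqref{eq:muunit}, the morphism expanded there is $\ru(1\bx\mu_0)$. Precompose with $f\bx\big(\frac1{l!}(L_1')^l\bx1\big)$ and sum over $l$. We find that
$$f\,\ru\,(1\bx e)=\ru\,(f\bx e)$$
is a linear combination of morphisms $D^j\mu_{h'}(\nu\bx D^k)\sa$, where each $\nu:X\bx X\ra\cV^{h''}$ factors through $f(X)\bx X$. Now precompose with $\sa^{-1}(\iota\bx1)\lu^{-1}$. By \eqref{eq:zigzag}, $f$ is a linear combination of the morphisms
$$D^j\,\mu_{h'}(\nu\iota\bx1)\lu^{-1}\,D^k.$$
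Each $c=\nu\iota$ is an element of $\cC$, and the lemma follows from \eqref{eq:mode}.
\end{proof}

\begin{lemma}\label{lem:split}
For all $h$ and $h'$, the module $\cV^h\bx\cV^{h'}$ is a direct summand of a finite direct sum of modules $\cV^{h''}$.
\end{lemma}

\begin{proof}
Let $X=\cV^h$ and $X'=\cV^{h'}$. Apply Lemma \ref{lem:crossing}(2) with $X_1=\cV^{h-l}$, $X_2=X$, $X_3=X'$ and target $X'$. Precompose with $\frac1{l!}(L_1')^l\bx1$ and sum over $l$. Using \eqref{eq:muunit}, we obtain a finite sum
$$\lu\,(e\bx1)\,\sa=\sum_sg_s\,(1\bx\nu_s),\qquad \nu_s:X\bx X'\ra\cV^{h_s},\quad g_s:X\bx\cV^{h_s}\ra X'.$$
By Lemma \ref{lem:pairing} there is an isomorphism $\Hom(X\bx Z,X')\cong\Hom(Z,X\bx X')$, natural in $Z$, which sends $\lu(e\bx1)\sa$ to the identity of $X\bx X'$. If it sends $g_s$ to $\tilde g_s$, then $\sum_s\tilde g_s\nu_s$ is the identity.
\end{proof}

Let $\cK_\cV\subset\cK$ be the full subcategory of subquotients of finite direct sums of the $\cV^h$. It is closed under duals by Lemma \ref{lem:pairing}. It is closed under $\bx$ by Lemma \ref{lem:split} and exactness. So $\cK_\cV$ is a rigid abelian tensor category.

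\begin{lemma}\label{lem:generator}
The category $\cK_\cV$ has enough projectives and enough injectives, and each of them is a direct summand of a finite direct sum of the $\cV^h$.
\end{lemma}

\begin{proof}
An object $P$ of $\cK$ has a largest quotient lying in $\cK_\cV$, because $P$ has finite length and $\cK_\cV$ is closed under direct sums and submodules. Every map from $P$ to an object of $\cK_\cV$ factors through this quotient. If $P$ is projective in $\cK$, the quotient is therefore projective in $\cK_\cV$, and we obtain enough projectives in this way. By rigidity, $\cK_\cV$ also has enough injectives, and the two classes coincide. A subquotient which is both projective and injective is a direct summand.
\end{proof}

\begin{thm}\label{thm:main}
Let $\cV$ be a simple vertex algebra of CFT type containing $\Theta=V^\kappa(\fg)$ at a good level $\kappa$, with currents which are even, primary of weight one, and integrate to an action of $G$. Let $\cC=\Com(\Theta,\cV)$. Then
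$$\End_\Theta(\cV)=\overline{U(\cC)},\qquad \End_\cC(\cV)=\overline{U(\Theta)}.$$
\end{thm}

\begin{proof}
In both cases the right side is contained in the left. Let $T\in\End_\Theta(\cV)$, and let $M$ be a finite sum of the $\cV^h$. Since $M$ has finite length, $T|_M$ is a finite sum of maps $\pi_{h'}T\pi_h$. On $M$, each $\pi_h$ is a polynomial in $D$. By Lemma \ref{lem:density}, $T$ agrees on $M$ with an element of $U(\cC)$. This proves the first equality.

Now let $T\in\End_\cC(\cV)$. By the first equality, $T$ commutes with $\End_\Theta(\cV)$. Given $v=(v_1,\dots,v_r)\in\cV^{\oplus r}$, the submodule $Z=U(\Theta)v$ belongs to $\cK_\cV$. By Lemma \ref{lem:generator}, $Z$ is the image of a homomorphism $\cV^{\oplus r'}\ra\cV^{\oplus r}$. This homomorphism is a matrix with entries in $\End_\Theta(\cV)$, so it commutes with $T$. Hence $Tv\in Z$, which means that some element of $U(\Theta)$ agrees with $T$ on $v_1,\dots,v_r$.
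\end{proof}

\subsection{The Howe correspondence}
For $Z\in\cK$, the space
$$\cM(Z)=\Hom(Z,\cV)=\bigoplus_h\Hom(Z,\cV^h)$$
is a $\cC$-module with finite-dimensional generalized weight spaces, and $\cM(\Theta)=\cC$. By Theorem \ref{thm:main}, $\cC$ and $\End_\Theta(\cV)$ have the same submodules in $\cV$ and in each $\cM(Z)$, and the same homomorphisms between subquotients of these modules.

Let $\cI$ be the set of isomorphism classes of indecomposable direct summands of $\cV$ as a $\hg$-module. For $X\in\cI$ the ring $\End(X)$ is local, so the maps $X\ra\cV$ which are not split injections form a submodule of $\cM(X)$. Let $N_X$ be the quotient. By the Krull--Schmidt theorem, any choice of graded sections $N_X\ra\cM(X)$ gives an isomorphism of graded $\hg$-modules
\begin{equation}\label{eq:decomp}
\bigoplus_{X\in\cI}X\otimes N_X\cong\cV.
\end{equation}
It can be chosen equivariant for any reductive group of automorphisms of $\cV$ that fixes $\Theta$ and $L$ pointwise. It is not in general a map of $\cC$-modules.

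\begin{thm}\label{thm:howe}
Under the hypotheses of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}
\item The $N_X$, for $X\in\cI$, are pairwise nonisomorphic simple $\cC$-modules, and every simple $\cC$-subquotient of $\cV$ is one of them.
\item The set $\cI$ is closed under duals and under taking indecomposable summands of tensor products.
\item For each simple object $S$ of $\cK_\cV$, there is a unique simple $\cC$-module $\vartheta(S)$, up to isomorphism, such that $S\otimes\vartheta(S)$ embeds in $\cV$ as a $\Theta\otimes\cC$-module. This embedding is unique up to a scalar. We have $\vartheta(S)=N_I$, where $I$ is the injective hull of $S$ in $\cK_\cV$. In particular $\vartheta$ is injective.
\item The functor $\cM$ from $\cK_\cV^{\rm op}$ to $\cC$-modules is fully faithful.
\end{enumerate}
\end{thm}

\begin{proof}
Put $A=\End_\Theta(\cV)$.

(1) Any split injection $X\ra\cV$ generates $\cM(X)$ over $A$, so $N_X$ is the unique simple quotient of $\cM(X)$. Let $p\in A$ be a projection onto a summand isomorphic to $X$. Then $pN_X\neq0$. If $X'\not\cong X$, a map $X'\ra\cV$ that factors through $X$ cannot be a split injection, so $pN_{X'}=0$. Hence the $N_X$ are pairwise nonisomorphic. Each vector of $\cV$ is fixed by a finite sum of such projections, so a simple subquotient $Q$ of $\cV$ satisfies $pQ\neq0$ for one of them. Then $Q$ is a quotient of $Ap\cong\cM(X)$, and so $Q\cong N_X$.

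(2) This follows from Lemmas \ref{lem:pairing} and \ref{lem:split}.

(3) By Lemma \ref{lem:generator} we may regard $I$ as a summand of $\cV$. Let $j:S\ra I\subset\cV$ be the inclusion. Any nonzero $g\in\cM(S)$ is injective, so $j=Tg$ for some $T\in A$, by the injectivity of $I$. Thus $Aj$ is the unique simple submodule of $\cM(S)$. It is a quotient of $\cM(I)$, so it is $N_I$. Embeddings $S\otimes N\ra\cV$ correspond to embeddings $N\ra\cM(S)$, and the claim follows.

(4) Let $Z,Z'\in\cK_\cV$, and let $\psi:\cM(Z)\ra\cM(Z')$ be a homomorphism. Since $\psi$ commutes with $A$, it induces maps $\Hom(Z,M)\ra\Hom(Z',M)$ which are natural in $M$, for $M$ a summand of a finite direct sum of the $\cV^h$. Choose an exact sequence $0\ra Z\xrightarrow{j}I_0\xrightarrow{d}I_1$ with $I_0$ and $I_1$ injective. Then $d\,\psi(j)=\psi(dj)=0$, so $\psi(j)=jg$ for a unique $g:Z'\ra Z$. Given $f:Z\ra M$, choose an embedding $b:M\ra I$ into an injective object, and write $bf=b'j$. Then $b\,\psi(f)=b'\psi(j)=bfg$, so $\psi(f)=fg$.
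\end{proof}

\subsection{Ideals of the commutant}
Since $\cC$ has a conformal vector, its ideals are its submodules. Applying Theorem \ref{thm:howe} to $\cC=\cM(\Theta)$, we see that $\cC$ has a unique simple quotient $N_\Theta$ and a unique minimal nonzero ideal $\vartheta(\Theta)$. The maximal ideal $\mathfrak r$ consists of the maps $\Theta\ra\cV$ which are not split injections.

\begin{thm}\label{thm:ideals}
Under the hypotheses of Theorem \ref{thm:main}, $\cC$ is simple if and only if $\cV$ is a semisimple $\hg$-module. For $X\in\cI$, the action of $\cC$ on $N_X$ factors through $\cC/\mathfrak r$ if and only if $\qdim X\neq0$.
\end{thm}

\begin{proof}
If $\cV$ is semisimple, then $\mathfrak r=0$. Conversely, if $\cC$ is simple then $\vartheta(\Theta)=N_\Theta$, so $\Theta$ is its own injective hull in $\cK_\cV$. The unit object is then projective, and $\cK_\cV$ is semisimple \cite[\S4.2]{EGNO}.

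Suppose that $\qdim X\neq0$. Let $c\in\mathfrak r$ have weight $h''$, and take morphisms $f:X\ra\cV^h$ and $p:\cV^{h'}\ra X$. By \eqref{eq:mode}, the endomorphism $p\,\pi_{h'}c_{(n)}f$ of $X$ has the form $g(c\bx1)\lu^{-1}$ with $g:\cV^{h''}\bx X\ra X$. Its trace is the composite of $c$ with the partial trace of $g$, which is a morphism $\cV^{h''}\ra\Theta$. Since $c$ is not split, this composite is zero. An endomorphism of $X$ is a scalar plus a nilpotent, and nilpotents have trace zero. So $p\,\pi_{h'}c_{(n)}f$ is nilpotent for all $p$, and $c_{(n)}f$ is zero in $N_X$.

Suppose that $\qdim X=0$, and let $f$ be a projection of some $\cV^h$ onto a summand isomorphic to $X$. The object $X\bx\cV^h$ is negligible, so $\Theta$ is not one of its summands \cite{EO}. By Lemma \ref{lem:density}, $f$ is a linear combination of operators $D^jc_{(n)}D^k$ with $c\in\mathfrak r$. Since $f$ acts nontrivially on $N_X$, so does $\mathfrak r$.
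\end{proof}

\section{Invariant chiral differential operators}

Let $V$ be a $G$-module on which $\fg$ acts faithfully. The level $\kappa=-\Tr_V$ of $\cS(V)$ is negative exactly when, on each simple ideal of $\fg$, the form $\Tr_V$ is more than half of the Killing form. We assume in this section that $\kappa$ is good. If $G$ is simple, this excludes only finitely many $V$ with $V^G=0$. Theorems \ref{thm:main}, \ref{thm:howe} and \ref{thm:ideals} then apply to $\cC=\cS(V)^{\fg[t]}$. We now determine the set $\cI$ when the action is generically free.

A module in $\cK$ is {\it tilting} if it and its contragredient both have filtrations by Weyl modules. The contragredient of $X$ has such a filtration if and only if $\Ext^1(\bV_\lambda,X)=0$ for all $\lambda$. The indecomposable tilting modules $\bT_\lambda$ are indexed by the dominant weights, and the lowest weight space of $\bT_\lambda$ is $E_\lambda$, in weight $h_\lambda$. For these facts see \cite{KL,So}.

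Let $s\in\cO(V)^G$ be homogeneous of degree $d>0$. Let $\bar s\in\cO(V^*)^G$ be its conjugate with respect to a Hermitian form which is invariant under a maximal compact subgroup. Both lie in $\cC$, since they have no double contractions with the currents. The next lemma is a variant of the faithfulness theorem of \cite{ADS}, and uses the same full contraction.

\begin{lemma}\label{lem:faithful}
Let $v$ be a vector in a $\cC$-module $M$. If each $s_{(n)}$ with $n\geq-1$ and each $\bar s_{(n)}$ with $n\geq0$ acts nilpotently on $v$, then $v=0$.
\end{lemma}

\begin{proof}
The modes of $s$ commute, as do those of $\bar s$, and $s_{(n)}v=\bar s_{(n)}v=0$ for $n\gg0$. So there is a constant $a$ such that for all $N$,
$$s(z)^Nv\in z^{N-a}M[[z]],\qquad \bar s(z)^Nv\in z^{-a}M[[z]].$$
By Wick's theorem, the operator product of $\bar s^N$ and $s^N$ has a pole of order $dN$. Its leading coefficient is the constant $c_N=\bar s(\partial)^Ns^N$, which is positive. By locality,
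$$\Psi(z_1,z_2)=(z_1-z_2)^{dN}\,\bar s(z_1)^Ns(z_2)^Nv\in z_1^{-a}z_2^{N-a}M[[z_1,z_2]],$$
and by associativity $\Psi(z,z)=c_Nv$. Taking $N>2a$ gives $v=0$.
\end{proof}

\begin{thm}\label{thm:tilting}
Suppose that $\kappa$ is good and that $V$ has a closed orbit with trivial stabilizer. Then $\cI=\{\bT_\lambda\}$, where $\lambda$ runs over all dominant weights of $G$. Thus
$$\cS(V)\cong\bigoplus_\lambda\bT_\lambda\otimes N_\lambda$$
as a $\hg$-module, where the $N_\lambda$ are nonzero, pairwise nonisomorphic simple modules over $\cS(V)^{\fg[t]}$. For each $d$, the component of $N_\lambda$ of charge $d$ and weight $\frac d2-h_\lambda$ is $\Hom_G(E_\lambda,\cO(V)_d)$.
\end{thm}

\begin{proof}
We may assume that $G$ is nontrivial. By Luna's slice theorem there is a nonconstant homogeneous $s\in\cO(V)^G$ such that $U=\{s\neq0\}$ is a principal $G$-bundle over the affine variety $U/G$. Fix $\lambda$, and let
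$$M=H^1(\fg[t],\fg;\cS(V)\otimes E_\lambda^*),$$
computed with cochains that vanish on $t^n\fg[t]$ for $n\gg0$. This is the rational cohomology of the arc group $G_\infty$, and it is a $\cC$-module. For $n\geq0$, the operator $s_{(n)}$ lowers the number of $\beta$'s, and $\bar s_{(n)}$ lowers the number of $\gamma$'s. So these operators are locally nilpotent on $M$.

The operator $s_{(-1)}$ commutes with $\fg[t]$, and localization is exact, so $M[s_{(-1)}^{-1}]$ is the first cohomology of $\cS(V)[s_{(-1)}^{-1}]\otimes E_\lambda^*$. Filter this module by the number of $\beta$'s. On the associated graded module, $s_{(-1)}$ acts as multiplication by $s$, and we obtain
$$\cO(U_\infty\times V^*_\infty)\otimes E_\lambda^*,$$
where the subscript $\infty$ denotes the arc space. This is an equivariant module over $\cO(U_\infty)$. Since $U_\infty\ra(U/G)_\infty$ is a principal $G_\infty$-bundle over an affine scheme, it has no higher cohomology. The filtration is exhaustive and bounded below, so $M[s_{(-1)}^{-1}]=0$. Thus $s_{(-1)}$ is locally nilpotent on $M$, and $M=0$ by Lemma \ref{lem:faithful}.

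By Frobenius reciprocity, $\Ext^1(\bV_\lambda,\cS(V)^h)=0$ for all $\lambda$ and $h$. The invariant form identifies $\cS(V)^h$ with its contragredient, so $\cS(V)^h$ is tilting.

The charge $d$ part of $\cS(V)$ is a direct sum of modules $\bT_\mu$. For $d\geq0$ its lowest weight is $\frac d2$, and its lowest weight space is $\cO(V)_d$. Hence $\cO(V)_d$ is the direct sum of the tops of those summands whose top lies in weight $\frac d2$. This gives the last assertion. Restriction to a closed free orbit maps $\cO(V)$ onto $\cO(G)$, so every $E_\lambda$ occurs in $\cO(V)$, and every $N_\lambda$ is nonzero. The rest is Theorem \ref{thm:howe}.
\end{proof}

For a simple group $G$, all but finitely many faithful $V$ with $V^G=0$ have a closed orbit with trivial stabilizer \cite{S}. In the situation of Theorem \ref{thm:tilting}, \eqref{eq:decomp} gives
$$\ch\cS(V)^{\fg[t]}=\sum_\lambda(\bT_\lambda:\bV_0)\,\ch N_\lambda.$$
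The multiplicities depend only on $G$ and $\kappa$, and they are given by Soergel's character formula for tilting modules \cite{So}.

\section{The cases $G=\GL_n$ and $G=\Sp_{2n}$}

Let $G=\GL_n$ and $V=\C^n\otimes\C^m$, with $m>n$. The level is $-m$, which is good, and $\cC$ contains the image $\Theta'$ of $V^{-n}(\mathfrak{sl}_m)$. Linshaw and Song \cite{LS} showed that $\cC=\Theta'$ for $m\geq2n+1$. For a dominant weight $\lambda$ of $\GL_n$, let $\lambda^+$ and $\lambda^-$ be the partitions formed by its positive entries and by the absolute values of its negative entries. Let $\tilde\lambda$ be the weight of $\mathfrak{sl}_m$ obtained by inserting $m-n$ zeros between the positive and the negative entries of $\lambda$.

Similarly, let $G=\Sp_{2n}$ and $V=\C^{2n}\otimes\C^m$, with $m>n+1$. The level is again $-m$, and it is good for all large $m$. By \cite{LSS,LS}, $\cC$ is the image of $V^{-2n}(\mathfrak{so}_{2m})$. A dominant weight $\lambda$ of $\Sp_{2n}$ is a partition with at most $n$ parts, and we regard it also as a weight of $\mathfrak{so}_{2m}$. In both cases we write $\bL_k(\mu)$ for the simple module of level $k$ over the second affine algebra whose top has highest weight $\mu$.

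\begin{thm}\label{thm:classical}
\begin{enumerate}
\item Let $m\geq2n+1$. On $\cS(\C^n\otimes\C^m)$, the enveloping algebras of $\widehat{\mathfrak{gl}}_n$ and $\widehat{\mathfrak{sl}}_m$ are dense in each other's centralizers. The summands are the $\bT_\lambda$, and $N_\lambda\cong\bL_{-n}(\tilde\lambda)$.
\item Let $m>n+1$, and suppose that $-m$ is a good level for $\mathfrak{sp}_{2n}$. On $\cS(\C^{2n}\otimes\C^m)$, the enveloping algebras of $\widehat{\mathfrak{sp}}_{2n}$ and $\widehat{\mathfrak{so}}_{2m}$ are dense in each other's centralizers. If $m\geq2n$, the summands are the $\bT_\lambda$, and $N_\lambda\cong\bL_{-2n}(\lambda)$.
\end{enumerate}
\end{thm}

\begin{proof}
The density statements are Theorem \ref{thm:main}. In (2), a tuple of vectors that spans $\C^{2n}$ has a closed free orbit, so Theorem \ref{thm:tilting} applies when $m\geq2n$. The module $E_\lambda$ first occurs in $\cS(V)$ in weight $|\lambda|/2$, and by Cauchy's formula its multiplicity space there is the Schur module $S_\lambda(\C^{2m})$. By \eqref{eq:decomp}, $N_\lambda$ vanishes below weight $|\lambda|/2-h_\lambda$, and its component of that weight is an $\mathfrak{so}_{2m}$-submodule of $S_\lambda(\C^{2m})$. By Theorem \ref{thm:tilting} this component contains $\Hom_G(E_\lambda,\cO(V)_{|\lambda|})=S_\lambda(\C^m)$, and hence a vector of the highest weight $\lambda$. Since $N_\lambda$ is simple, it is $\bL_{-2n}(\lambda)$.

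In (1), we name the generators so that the $\beta$'s transform as $\C^n\otimes\C^m$. Exchanging the roles of $\beta$ and $\gamma$ in the first $n$ copies of $\C^n$ identifies $\cS(V)$ with $\cS(V')$, where $V'$ is a sum of $m-n$ copies of $\C^n$ and $n$ copies of its dual. This module has a closed free orbit, so Theorem \ref{thm:tilting} applies. Now $E_\lambda$ first occurs in weight $(|\lambda^+|+|\lambda^-|)/2$, with multiplicity space $S_{\lambda^+}(\C^m)\otimes S_{\lambda^-}(\C^m)^*$. The highest weight of this space is $\tilde\lambda$. The corresponding vector involves only $\beta$'s from the first $n$ copies and $\gamma$'s from the last $n$, so it lies in $\cO(V')$. We conclude as before.
\end{proof}

The bound in (1) cannot be lowered. This settles the range $n<m\leq2n$, which was left open in \cite{LS}.

\begin{cor}
For $m>n$, we have $\cS(\C^n\otimes\C^m)^{\mathfrak{gl}_n[t]}=\Theta'$ if and only if $m\geq2n+1$.
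\end{cor}

\begin{proof}
In view of \cite{LS}, we need only consider $n<m\leq2n$. The lowest weight space of charge $-n$ contains $\Lambda^n\C^n\otimes\Lambda^n\C^m$. Since $m-n\leq n$, the lowest weight space of charge $m-n$ contains $(\Lambda^{m-n}\C^n\otimes\Lambda^{m-n}\C^m)^*$. The center of $\mathfrak{gl}_n$ acts by a scalar on each $X\in\cI$, and this scalar determines the charge. So by \eqref{eq:decomp} there are nonisomorphic $X,X'\in\cI$ such that the lowest weight spaces of $N_X$ and $N_{X'}$ contain $\Lambda^n\C^m$ and $(\Lambda^{m-n}\C^m)^*$, respectively. These two $\mathfrak{sl}_m$-modules are isomorphic. If $\cC$ were $\Theta'$, the simple modules $N_X$ and $N_{X'}$ would be isomorphic, contradicting Theorem \ref{thm:howe}(1).
\end{proof}

\begin{remark}
In Theorem \ref{thm:classical}(2), let $m\geq2n+2$. The tilting modules of nonzero quantum dimension are those in the fundamental alcove \cite{AP}, which here is given by $\lambda_1\leq m-2n-2$. By Theorem \ref{thm:ideals}, this is exactly the condition for $\bL_{-2n}(\lambda)$ to be a module over the simple affine vertex algebra of $\mathfrak{so}_{2m}$ at level $-2n$. For $n=1$ this agrees with the classification in \cite{AKMPP}.
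\end{remark}

\section{Commutants inside $bc\beta\gamma$-systems and affine vertex algebras}

Let $\cE(W)$ be the $bc$-system of a $G$-module $W$, with generators of weight $\frac12$. Then $\cE(W)\otimes\cS(V)$ is simple of CFT type and has level $\Tr_W-\Tr_V$. Whenever this level is good, Theorems \ref{thm:main}, \ref{thm:howe} and \ref{thm:ideals} apply to $(\cE(W)\otimes\cS(V))^{\fg[t]}$. The same is true for the symplectic bosons of a symplectic $G$-module, since no polarization was used in Sections 3 and 4.

Finally, let $G$ be a connected reductive subgroup of a connected reductive group $\tilde G$. Let $\tilde\kappa$ be a negative level for $\tilde\fg$ whose restriction to $\fg$ is good. Then $\cV=V^{\tilde\kappa}(\tilde\fg)$ is simple of CFT type. It is free over $U(t^{-1}\fg[t^{-1}])$ by the Poincar\'e--Birkhoff--Witt theorem. Hence each $\cV^h$ has a filtration by Weyl modules, and being self-contragredient, it is tilting. We obtain
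$$V^{\tilde\kappa}(\tilde\fg)\cong\bigoplus_\lambda\bT_\lambda\otimes N_\lambda,$$
where the nonzero $N_\lambda$ are pairwise nonisomorphic simple modules over the coset $V^{\tilde\kappa}(\tilde\fg)^{\fg[t]}$.

\begin{thebibliography}{AKMPP}

\bibitem[AKMPP]{AKMPP} D. Adamovi\'c, V. Kac, P. M\"oseneder Frajria, P. Papi, and O. Per\v se, \textit{An application of collapsing levels to the representation theory of affine vertex algebras}, Int. Math. Res. Not. (2020).

\bibitem[AR]{AR} A. Adamovich and G. Rybnikov, \textit{Tilting modules for classical groups and Howe duality in positive characteristic}, Transform. Groups 1 (1996).

\bibitem[An]{An} H. H. Andersen, \textit{The strong linkage principle for quantum groups at roots of 1}, J. Algebra 260 (2003).

\bibitem[AP]{AP} H. H. Andersen and J. Paradowski, \textit{Fusion categories arising from semisimple Lie algebras}, Comm. Math. Phys. 169 (1995).

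\bibitem[APW]{APW} H. H. Andersen, P. Polo, and K. Wen, \textit{Representations of quantum algebras}, Invent. Math. 104 (1991).

\bibitem[ADS]{ADS} T. Arakawa, X. Dai, and B. Song, \textit{Faithful localization of vertex algebra modules}, arXiv:2610.34953.

\bibitem[CKLR]{CKLR} T. Creutzig, S. Kanade, A. Linshaw, and D. Ridout, \textit{Schur--Weyl duality for Heisenberg cosets}, Transform. Groups 24 (2019).

\bibitem[CKM]{CKM} T. Creutzig, S. Kanade, and R. McRae, \textit{Gluing vertex algebras}, Adv. Math. 396 (2022).

\bibitem[CL]{CL} T. Creutzig and A. Linshaw, \textit{Cosets of affine vertex algebras inside larger structures}, J. Algebra 517 (2019).

\bibitem[DLM]{DLM} C. Dong, H. Li, and G. Mason, \textit{Compact automorphism groups of vertex operator algebras}, Int. Math. Res. Not. (1996).

\bibitem[Do]{Do} S. Donkin, \textit{On tilting modules for algebraic groups}, Math. Z. 212 (1993).

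\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, and V. Ostrik, \textit{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem[EO]{EO} P. Etingof and V. Ostrik, \textit{On semisimplification of tensor categories}, arXiv:1801.04409.

\bibitem[F]{F} I. Frenkel, \textit{Representations of affine Lie algebras, Hecke modular forms and Korteweg--de Vries type equations}, Lecture Notes in Math. 933, Springer, 1982.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang, and J. Lepowsky, \textit{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[FZ]{FZ} I. Frenkel and Y. Zhu, \textit{Vertex operator algebras associated to representations of affine and Virasoro algebras}, Duke Math. J. 66 (1992).

\bibitem[Ha]{Ha} K. Hasegawa, \textit{Spin module versions of Weyl's reciprocity theorem for classical Kac--Moody Lie algebras}, Publ. Res. Inst. Math. Sci. 25 (1989).

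\bibitem[H]{H} R. Howe, \textit{Remarks on classical invariant theory}, Trans. Amer. Math. Soc. 313 (1989).

\bibitem[Hu]{Hu} Y.-Z. Huang, \textit{On the applicability of logarithmic tensor category theory}, arXiv:1702.00133.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky, and L. Zhang, \textit{Logarithmic tensor category theory I--VIII}, arXiv:1012.4193 and sequels.

\bibitem[KR]{KR} V. Kac and A. Radul, \textit{Representation theory of the vertex algebra $W_{1+\infty}$}, Transform. Groups 1 (1996).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \textit{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. 6 (1993) and 7 (1994).

\bibitem[Li]{Li} H. Li, \textit{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra 96 (1994).

\bibitem[LL]{LL} B. Lian and A. Linshaw, \textit{Howe pairs in the theory of vertex algebras}, J. Algebra 317 (2007).

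\bibitem[Lin]{Lin} X. Lin, \textit{Mirror extensions of rational vertex operator algebras}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[LSS]{LSS} A. Linshaw, G. Schwarz, and B. Song, \textit{Arc spaces and the vertex algebra commutant problem}, Adv. Math. 277 (2015), arXiv:1201.0161.

\bibitem[LS]{LS} A. Linshaw and B. Song, \textit{Cosets of free field algebras via arc spaces}, arXiv:2109.09050.

\bibitem[Lu]{Lu} G. Lusztig, \textit{Monodromic systems on affine flag manifolds}, Proc. Roy. Soc. London Ser. A 445 (1994); errata, 450 (1995).

\bibitem[MI]{MI} R. McRae, \textit{A general mirror equivalence theorem for coset vertex operator algebras}, Sci. China Math. 67 (2024).

\bibitem[MII]{MII} R. McRae, \textit{Deligne tensor products of categories of modules for vertex operator algebras}, arXiv:2304.14023.

\bibitem[S]{S} G. Schwarz, \textit{Lifting differential operators from orbit spaces}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

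\bibitem[So]{So} W. Soergel, \textit{Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory 2 (1998).

\bibitem[T]{T} T. Tanisaki, \textit{Character formulas of Kazhdan--Lusztig type}, Fields Inst. Commun. 40, Amer. Math. Soc., 2004.

\bibitem[Z]{Z} L. Zhang, \textit{Vertex tensor category structure on a category of Kazhdan--Lusztig}, New York J. Math. 14 (2008).

\bibitem[Zhu]{Zhu} M. Zhu, \textit{Vertex operator algebras associated to modified regular representations of affine Lie algebras}, Adv. Math. 219 (2008).

\end{thebibliography}

\end{document}
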